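\documentclass[twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\Sch}{{\mathcal S}}
\newcommand{\Air}{{\mathcal A}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\vep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Nearly invariant subspaces of the Fock space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all closed subspaces of the Bargmann--Segal--Fock space in which
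zeros of functions can be divided out. They are exactly the negative spectral
subspaces of convex quadratic Hamiltonians, and so they correspond to ellipses,
strips, parabolas and half-planes. Up to a metaplectic transformation, every
nontrivial one is a Hermite, Paley--Wiener or Airy de Branges space, or the Hardy
space. As applications, we find the de Branges spaces contained in the Fock space,
obtain a completeness criterion for Lagrange interpolation systems, and list the
possible local limits of random normal matrices with a $C^2$ potential.
\end{abstract}

\maketitle

\section{Introduction}

Much of de Branges' theory is a study of the subspaces in which zeros of functions
can be divided out. Such subspaces also occur in the Bargmann--Segal--Fock space,
for instance as closed spans of Lagrange interpolation systems and as scaling
limits of spaces of polynomials. In this paper we find all of them. The list is
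short, and it is built from three classical kinds of de Branges spaces and the
Hardy space.

\subsection{Division in Fock and de Branges spaces}
Given a weight $W$ on $\C$, the {\it Fock-type space} $\FF_W$ is formed by the
entire functions $F$ with $FW\in L^2(\C,dm)$, where $m$ is the area measure.
The {\it Fock space} $\FF$ has the norm
$$
 \|F\|^2=\frac1\pi\int_\C |F(z)|^2e^{-|z|^2}dm(z).
$$
Let $E$ be an entire function without real zeros such that $|E(z)|>|E(\bar z)|$ in
the upper half-plane. The {\it de Branges space} $\HH(E)$ is formed by the entire
functions $F$ for which $F(z)/E(z)$ and $\overline{F(\bar z)}/E(z)$ lie in the
Hardy space $H^2$ of that half-plane, with the norm $\|F/E\|_{L^2(\R)}$
(see \cite{db}). For $E(z)=e^{-iaz}$ this is the Paley--Wiener space $PW_a$.

A space $\HH$ of entire functions has the {\it division property} if
$$
 F\in\HH,\quad w\in\C,\quad F(w)=0\quad\Longrightarrow\quad \frac{F(z)}{z-w}\in\HH .
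$$
A closed subspace with this property is called {\it nearly invariant}. If it is
nonzero, its elements have no common zeros. In a de Branges space, the nearly
invariant subspaces that are symmetric under complex conjugation form a chain.
This is de Branges' ordering theorem \cite[Theorem 35]{db}.

Baranov and Bommier-Hato \cite{bb} proved that every de Branges space is a
Fock-type space with an equivalent norm, and that the weight can be taken to
depend only on $\Im z$ precisely for the Paley--Wiener spaces. It is therefore
natural to ask what becomes of de Branges' structure theory in Fock-type spaces.
Aleman, Baranov, Belov and Hedenmalm \cite{abbh} took up this question. They
described the backward shift invariant subspaces when the polynomials are dense,
and proved an ordering theorem for spaces of zero exponential type. They also
showed by examples that ordering fails for spaces of larger growth. As far as we
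know, the nearly invariant subspaces of $\FF$ itself have not been described.

The same subspaces are met in random matrix theory. Ameur, Kang and Makarov
\cite{akm} showed that the local limits of random normal matrices are governed by
spaces contractively contained in $\FF$, and they identified the limits under an
assumption of translation invariance. Singular boundary points were studied in
\cite{akmw}. Hedenmalm and Wennman \cite{hw} proved universality at regular
boundary points for real-analytic potentials. Our description yields a list of
the possible limits with no assumption of symmetry, analyticity or regularity of
the boundary.

\section{Main results}

\subsection{Subspaces and quadratic Hamiltonians}
We identify $L^2(\R)$ with $\FF$ by the unitary Bargmann transform
\begin{equation}\label{barg}
 f\longmapsto F(z)=\pi^{-1/4}\int_\R f(x)\,e^{-z^2/2+\sqrt2\,zx-x^2/2}dx .
\end{equation}
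Let $X$ be multiplication by $x$, and let $D=-i\,d/dx$. Then multiplication by $z$
and differentiation in $\FF$ become
$$
 a^*=(X-iD)/\sqrt2,\qquad a=(X+iD)/\sqrt2 .
$$
Their common domain is the Hilbert space $\Sigma=\{f: f,Xf,Df\in L^2(\R)\}$, which
corresponds to $\{F\in\FF: zF\in\FF\}$. The Schwartz space is denoted by $\Sch$.

For a real polynomial $q(\xi,\eta)$ of degree at most two, let $Q=q(X,D)$, where
$\xi\eta$ is replaced by $(XD+DX)/2$. This operator is essentially self-adjoint
on $\Sch$. Let $\GG$ be the group generated by all the operators $e^{iQ}$. We use
the following standard facts \cite[Chapters 1 and 4]{fol}.
\begin{itemize}
\item Each $U\in\GG$ maps $\Sch$ and $\Sigma$ onto themselves, and the groups
$e^{itQ}$ are differentiable on $\Sch$.
\item We have $U^*q(X,D)U=(q\circ\kappa)(X,D)$, where $\kappa$ is an affine map of
$\R^2$ with determinant one. Every such map arises from some $U\in\GG$.
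\item The group $\GG$ contains the translations, modulations and dilations of
$L^2(\R)$. It also contains the {\it rotations} $F(z)\mapsto F(e^{i\theta}z)$ and
the {\it Weyl shifts}
$$
 T_\zeta F(z)=F(z-\zeta)\,e^{\bar\zeta z-|\zeta|^2/2},\qquad \zeta\in\C .
$$
\end{itemize}

Let $\PP_n$ be the space of polynomials of degree less than $n$. The {\it Airy
space} is
$$
 \Air=\Big\{\int_0^\infty \Ai(x+s)\,u(s)\,ds:\ u\in L^2(0,\infty)\Big\}\subset L^2(\R).
$$

\begin{theorem}\label{main}
For a closed subspace $\HH$ of $\FF$, the following are equivalent\textup:
\begin{enumerate}
\item[(i)] $\HH$ is nearly invariant\textup;
\item[(ii)] $\HH$ is the range of the spectral projection
$\chi_{(-\infty,0)}(q(X,D))$, where $q$ is a convex real polynomial of degree at
most two\textup;
\item[(iii)] $\HH=\{0\}$, or $\HH=\FF$, or $\HH=U\HH_0$, where $U\in\GG$ and $\HH_0$
is one of the subspaces of $L^2(\R)$ in the table below.
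\end{enumerate}
$$
\begin{array}{l|l|l}
 \HH_0 & q & \{q<0\}\\ \hline
 e^{-x^2/2}\PP_n,\ n\ge1 & \xi^2+\eta^2-2n & \text{ellipse}\\
 PW_1 & \eta^2-1 & \text{strip}\\
 \Air & \eta^2+\xi & \text{parabola}\\
 H^2 & -\eta & \text{half-plane}
\end{array}
$$
\end{theorem}

The first three rows are the de Branges spaces whose reproducing kernels are the
Hermite, sine and Airy kernels. In terms of $\FF$, ellipses give the spaces
$G\PP_n$, where $G$ is a {\it Gaussian}, that is, $G(z)=e^{\alpha z^2+\beta z}$ with
$|\alpha|<1/2$. Strips and half-planes give, up to a rotation, the spaces with the
reproducing kernels
\begin{equation}\label{strip}
 K(z,w)=\frac{e^{z\bar w}}{\sqrt\pi}\int_I
 \exp\Big(-\Big(x-\frac{z+\bar w}{\sqrt2}\Big)^2\Big)dx,
\end{equation}
where $I$ is a bounded interval or a half-line.

The same four shapes appear in Sakai's theorem \cite{sak}. Apart from degenerate
cases, they are the complements of the planar domains over which every integrable
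analytic function has zero integral. Theorem \ref{main} may be viewed as a
quantized form of that result, although the proof does not use it.

\subsection{De Branges subspaces and Lagrange systems}
Division by $e^{z^2/2}$ turns $\FF$ into a Fock-type space whose weight depends
only on $\Im z$. The next statement is thus a counterpart, for subspaces, of the
theorem of \cite{bb} on such weights.

\begin{corollary}\label{cdb}
Let $\HH(E)$ be an infinite-dimensional de Branges space, and let $G$ be an entire
function without zeros. Then $G\HH(E)$ is a closed subspace of $\FF$ if and only if
$G\HH(E)=e^{z^2/2+ibz}PW_a$ for some $a>0$ and $b\in\R$.
\end{corollary}

Belov \cite{bel} proved that the system biorthogonal to a complete and minimal
system of reproducing kernels in $\FF$ is complete. Such a biorthogonal system
consists of the quotients of one entire function by its linear factors.
Theorem \ref{main} decides the completeness of these quotients for any function
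in $\FF$ with simple zeros.

\begin{corollary}\label{lagr}
Let $F\in\FF$ have infinitely many zeros, all of them simple. The system
$\{F(z)/(z-\lambda)\}_{F(\lambda)=0}$ fails to be complete in $\FF$ if and only if
$F\in UH^2$ or $F\in U\Air$ for some $U\in\GG$.
\end{corollary}

\subsection{Limits of reproducing kernels}
We write $K_\HH$ for the reproducing kernel of a closed subspace $\HH\subset\FF$.

\begin{theorem}\label{lim}
Let $W_n\ge0$ be measurable functions converging to $\pi^{-1/2}e^{-|z|^2/2}$
uniformly on compact sets. Let $\HH_n$ be a reproducing kernel Hilbert space of
entire functions with the norm $\|FW_n\|_{L^2(\C)}$ and with the division
property. Then the kernels of the spaces $\HH_n$ form a normal family, and every
limit kernel has one of the following forms\textup:
\begin{enumerate}
\item[(a)] $K_\HH$, where $\HH$ is one of the subspaces in Theorem \ref{main}\textup;
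\item[(b)] $(1-t)K_{G\PP_k}+tK_{G\PP_{k+1}}$, where $G$ is a Gaussian, $k\ge0$ and
$0<t<1$.
\end{enumerate}
\end{theorem}

Let $V:\C\to\R$ be continuous, and suppose that $V(z)\ge(2+\delta)\log|z|$ for some
$\delta>0$ and all large $|z|$. In the random normal matrix model, the eigenvalues
$\lambda_1,\dots,\lambda_n$ have a joint density proportional to
$\prod_{j<k}|\lambda_j-\lambda_k|^2\prod_je^{-nV(\lambda_j)}$.

\begin{corollary}\label{rnm}
Assume that $V$ is of class $C^2$ near $z_0$ and that $\partial\bar\partial V(z_0)>0$.
Let $z_n\to z_0$ and $r_n=(n\,\partial\bar\partial V(z_n))^{-1/2}$. Then every
subsequence has a further subsequence along which the correlation functions of
the points $(\lambda_j-z_n)/r_n$ converge locally uniformly to
$$
 \det\big(K(w_j,w_k)\big)_{j,k}\ \prod_j\pi^{-1}e^{-|w_j|^2},
$$
where $K$ is one of the kernels in Theorem \ref{lim}.
\end{corollary}

The kernels in (a) are known individually. The whole plane and the half-plane give
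the bulk and the edge of the Ginibre ensemble. Strips and parabolas give the bulk
\cite{fks} and the edge \cite{ben} in the regime of weak non-Hermiticity. The new
point is that the list is complete. Corollary \ref{rnm} does not say which kernel
occurs at a given point.

\subsection{Organization of the paper}
Section \ref{ex} treats the model subspaces. In Section \ref{dif} we show that a
nearly invariant subspace is also stable under differentiation, in a suitable
sense, and deduce that near invariance is preserved by $\GG$. In Section \ref{com}
we use this to prove that the commutators of the orthogonal projection onto the
subspace with $X$ and $D$ have rank at most two. A determinant built from these
commutators gives a quadratic Hamiltonian that commutes with the projection, and
Theorem \ref{main} follows in Section \ref{pf}. The applications are proved in
Section \ref{app}.

\section{Intervals and parabolas}\label{ex}

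If $F\in\FF$ and $F(w)=0$, then $F/(z-w)\in\Sigma$. Hence a closed subspace $\HH$
is nearly invariant if and only if
\begin{equation}\label{div}
 g\in\Sigma,\quad w\in\C,\quad (a^*-w)g\in\HH\quad\Longrightarrow\quad g\in\HH .
\end{equation}

Put $\psi(x)=e^{ix^3/3}$. Multiplication by $\psi$ maps $\Sch$ onto itself, and
$\psi D\psi^{-1}=D-X^2$. So $\psi H^2$ is the negative spectral subspace of $X^2-D$,
and it is the image of $\Air$ under a rotation. In the same way, the images of
$PW_1$ and $H^2$ under $\GG$ are the images of the spaces $L^2(I)$, where $I$ is a
bounded interval or a half-line, respectively.

\begin{lemma}\label{models}
{\rm (a)} For a measurable set $S\subset\R$, the space $L^2(S)$ is nearly invariant
if and only if $S$ is an interval up to a null set.

{\rm (b)} The space $\psi H^2$ is nearly invariant, and its orthogonal complement
is not.

{\rm (c)} If $\HH=L^2(I)$ for an interval $I$, or $\HH=\psi H^2$, then $X$ and $D$
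map $\HH\cap\Sigma$ into $\HH$.
\end{lemma}

\begin{proof}
(a) Let $S$ be an interval, and let $g$ be as in \eqref{div}. On each component of
the complement of $S$, the function $g$ is a multiple of $e^{x^2/2-\sqrt2wx}$.
These components are unbounded and $g\in L^2$, so $g$ vanishes there.

Conversely, let $L^2(S)$ be nearly invariant, and let $S$ have positive measure on
both sides of a point $c$. Choose $h\in L^2(S)$ with compact support such that
$\int_\R he^{-s^2/2}ds=0$ and $\int_{-\infty}^che^{-s^2/2}ds\ne0$. The function
$$
 g(x)=-e^{x^2/2}\int_{-\infty}^xh(s)e^{-s^2/2}ds
$$
has compact support, belongs to $\Sigma$, and satisfies $\sqrt2\,a^*g=h$. So
$g\in L^2(S)$. Since $g$ is continuous and $g(c)\ne0$, almost all points near $c$
are in $S$. Thus $S$ is an interval up to a null set.

(b) To $g\in L^2(\R)$ we associate the Fourier transform $u(t)$ of $\psi^{-1}g$.
Then $\psi H^2$ becomes $L^2(0,\infty)$, and
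\begin{equation}\label{trep}
 X=i\partial_t,\qquad D=t-\partial_t^2,\qquad
 \sqrt2\,a^*=i(\partial_t^2+\partial_t-t).
\end{equation}
Let $g$ be as in \eqref{div}. Then $u,u'\in L^2$. On $(-\infty,0)$ we have
$u=e^{-t/2}y$, where $y''=(t+c)y$ for a complex constant $c$. By the asymptotics of
the Airy functions, every solution of this equation satisfies
$|y|+|y'|\le Ce^{C|t|^{1/2}}$ as $t\to-\infty$. The Wronskian of two solutions is
constant, so a nonzero solution also satisfies $|y|+|y'|\ge C^{-1}e^{-C|t|^{1/2}}$.
Because of the factor $e^{-t/2}$, this is incompatible with $u,u'\in L^2$. Hence
$u=0$ on $(-\infty,0)$.

For the complement, take $u\in\Sch$ equal to $e^{-t/2}\Ai(t+1/4)$ for $t\ge-1$.
Then $a^*g$ is orthogonal to $\psi H^2$, while $g$ is not.

(c) The operators $X$ and $D$ are differential operators in the variable $x$ and,
by \eqref{trep}, in the variable $t$. So they do not enlarge supports.
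\end{proof}

\section{Differentiation and the action of $\GG$}\label{dif}

In this section and the next, $\HH$ is a nonzero nearly invariant subspace. Put
$$
 \DD=\{F\in\HH: zF\in\HH\},\qquad \HH_w=\{F\in\HH:F(w)=0\}.
$$
By the division property, $(z-w)\DD=\HH_w$. This subspace has codimension one in
$\HH$ for every $w$.

\begin{lemma}\label{der}
If $F\in\DD$, then $F'\in\HH$. Consequently,
$$
 \DD=\{f\in\Sigma:\ f,Xf,Df\in\HH\}.
$$
\end{lemma}

\begin{proof}
Weyl shifts preserve near invariance, and
$$
 zT_\zeta F=T_\zeta(zF+\zeta F),\qquad (T_\zeta F)'=T_\zeta(F'+\bar\zeta F).
$$
So we may assume that $F(0)\ne0$. Below, $R\ge1$, the constants do not depend on
$R$, and the sums run over the zeros $\lambda$ of $F$ with multiplicities.

Since $|F(z)|\le\|F\|e^{|z|^2/2}$, there are at most $CR^2$ zeros in the disc
$|z|\le4R$. The classical lemma on the logarithmic derivative
\cite[\S3.9, Lemma $\alpha$]{tit} gives
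\begin{equation}\label{logder}
 \Big|\frac{F'(z)}{F(z)}-\sum_{|\lambda|\le4R}\frac1{z-\lambda}\Big|\le CR,
 \qquad |z|\le2R .
\end{equation}
Choose a function $0\le\chi_R\le1$ with Lipschitz constant $1/R$, equal to $1$ for
$|z|\le R$ and to $0$ for $|z|\ge2R$. Put
$$
 s_R(z)=\sum_\lambda\frac{\chi_R(\lambda)}{z-\lambda},\qquad
 b_R=s_R-\chi_R\,\frac{F'}{F}.
$$
By \eqref{logder},
$$
 |b_R(z)|\le\sum_{|\lambda|\le4R}\frac{|\chi_R(\lambda)-\chi_R(z)|}{|z-\lambda|}+CR
 \le C'R,\qquad z\in\C .
$$
The function $b_R$ is analytic for $|z|<R$. Let $l_R$ be its Taylor polynomial of
degree one at the origin. The Cauchy estimates and the Schwarz lemma yield
$$
 |b_R(z)-l_R(z)|\le C\min\big(|z|^2/R,\,|z|\big),\qquad z\in\C .
$$

The function $F_R=(s_R-l_R)F$ is a finite linear combination of $F$, $zF$ and the
quotients $F/(z-\lambda)$. Hence $F_R\in\HH$. Moreover,
$$
 F_R-F'=(\chi_R-1)F'+(b_R-l_R)F .
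$$
The right-hand side tends to zero pointwise as $R\to\infty$, and it is dominated
by $|F'|+C|zF|$. Since $zF\in\FF$, we also have $F'\in\FF$. Therefore $F_R\to F'$ in
$\FF$.
\end{proof}

We call $\ell=\alpha a^*+\beta a+\gamma$ a {\it creation operator} if
$|\alpha|>|\beta|$, that is, if $[\ell^*,\ell]>0$. The creation operators form a
connected set. They are exactly the nonzero multiples of the operators $Ua^*U^*$
with $U\in\GG$.

A one-dimensional nearly invariant subspace is spanned by a function without
zeros, hence by a Gaussian. The multiples of Gaussians are exactly the functions
in $\FF$ annihilated by some $\ell^*$. So the one-dimensional nearly invariant
subspaces are the spaces $U\PP_1$, $U\in\GG$. More generally, if $G=U1$ and
$\ell=Ua^*U^*$, then $U\PP_n$ is spanned by $G,\ell G,\dots,\ell^{n-1}G$. Thus
$U\PP_n=G\PP_n$.

\begin{lemma}\label{cov}
For every $U\in\GG$, the subspace $U\HH$ is nearly invariant.
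\end{lemma}

\begin{proof}
We may assume that $\dim\HH\ge2$. For a creation operator $\ell$ and $f\in\Sigma$,
$$
 \|\ell f\|^2=\|\ell^*f\|^2+(|\alpha|^2-|\beta|^2)\|f\|^2 .
$$
The operators $X$ and $D$ are linear combinations of $\ell$, $\ell^*$ and the
identity. So $\ell$ is bounded below as a map from $\Sigma$ to $L^2$.

By Lemma \ref{der}, $\DD$ is a closed subspace of $\Sigma$, and $\ell\DD\subset\HH$.
The maps $\ell:\DD\to\HH$ are bounded below and depend continuously on
$(\alpha,\beta,\gamma)$. By the stability of the index
\cite[Chapter IV, Theorem 5.17]{kato}, the codimension of $\ell\DD$ in $\HH$ does not
depend on $\ell$. For $\ell=a^*$ it equals one.

Put $\HH'=U\HH$ and $\DD'=U\DD$. Then $a$ and $a^*$ map $\DD'$ into $\HH'$. Since
$U^*(a^*-w)U$ is a creation operator, $(z-w)\DD'$ has codimension one in $\HH'$ for
every $w$. If $w$ is not a common zero of $\HH'$, it follows that
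\begin{equation}\label{hw}
 (z-w)\DD'=\{F\in\HH':F(w)=0\},
\end{equation}
and so we can divide by $z-w$ in $\HH'$.

It remains to show that there are no common zeros. Suppose that $w_0$ is one, and
let $k\ge1$ be the least order of vanishing at $w_0$ in $\HH'$. If $F\in\DD'$, then
$F$ and $F'$ both lie in $\HH'$, so $F$ vanishes at $w_0$ to order at least $k+1$.
Hence each hyperplane \eqref{hw} is contained in the hyperplane
$\{F\in\HH':F^{(k)}(w_0)=0\}$, and so coincides with it. A function in the latter
hyperplane then vanishes at every $w$. This gives $\dim\HH'=1$, a contradiction.
\end{proof}

\section{Commutators of the projection}\label{com}

Let $P$ be the orthogonal projection onto $\HH$, and let $P^\perp=I-P$.
Lemma \ref{cov} lets us replace the Gaussian weight by weights concentrated
closer and closer to the real line. In the limit we get information about $X$.
The identity \eqref{dbid} below is the one used in the ordering theorems of
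\cite{db,abbh}.

\begin{lemma}\label{res}
Let $Y=\alpha X+\beta D$ with real $\alpha,\beta$. For $w\notin\R$, the operator
$P^\perp(Y-w)^{-1}P$ has rank at most one.
\end{lemma}

\begin{proof}
After a rotation and a multiplication by a constant, we may assume that $Y=X$.
For $\vep>0$ put
$$
 B_\vep f(z)=\frac1{\sqrt{2\pi\vep}}\int_\R f(x)e^{-(z-x)^2/(2\vep)}dx,\qquad
 d\mu_\vep=\frac{e^{-(\Im z)^2/\vep}}{\sqrt{\pi\vep}}\,dm .
$$
By Plancherel's theorem, $B_\vep$ is an isometry of $L^2(\R)$ into $L^2(\mu_\vep)$.
It is obtained from \eqref{barg} by a dilation of $f$, a dilation of $z$ and a
multiplication by a function without zeros. By Lemma \ref{cov}, the space
$B_\vep\HH$ has the division property.

For $f,h\in L^2(\R)$, consider the measures
$B_\vep f\,\overline{B_\vep h}\,d\mu_\vep$. Their total variations are at most
$\|f\|\,\|h\|$. As $\vep\to0$, they converge weak-$*$ to the measure $f\bar h\,dx$
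on $\R$. This is clear when the Fourier transforms of $f$ and $h$ are in
$C_c^\infty$, and it follows in general by density. The function $1/z$ is the sum
of a function in $C_0(\C)$ and a function with arbitrarily small $L^1(\C)$ norm.
Hence the Cauchy transforms
$$
 c_\vep(f,h;w)=\int_\C\frac{B_\vep f(z)\,\overline{B_\vep h(z)}}{z-w}\,d\mu_\vep(z)
$$
converge in $L^1_{\rm loc}(\C)$ to $\langle(X-w)^{-1}f,h\rangle$.

Let $f_1,f_2\in\HH$ be nonzero, let $h_1,h_2\perp\HH$, and put $F_j=B_\vep f_j$. For
each $w$, the function $(F_1(z)F_2(w)-F_2(z)F_1(w))/(z-w)$ belongs to $B_\vep\HH$.
It is orthogonal to $B_\vep h_k$, so
\begin{equation}\label{dbid}
 F_2(w)\,c_\vep(f_1,h_k;w)=F_1(w)\,c_\vep(f_2,h_k;w),\qquad k=1,2 .
\end{equation}
Thus $\det\big(c_\vep(f_j,h_k;w)\big)=0$ for almost every $w$. Let $\vep\to0$ along a
sequence on which the four entries converge almost everywhere. We obtain
$\det\big(\langle(X-w)^{-1}f_j,h_k\rangle\big)=0$ for almost every $w$, and by
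continuity for every $w\notin\R$.
\end{proof}

We understand the commutator $i[Y,P]$ as the Hermitian form
$$
 C_Y(f,g)=i\langle Pf,Yg\rangle-i\langle Yf,Pg\rangle
$$
on the domain of $Y$. We also regard it as an operator from $\Sigma$ to the dual
space $\Sigma'\subset\Sch'$. Note that
\begin{equation}\label{ker}
 f,\,Yf\in\HH\quad\Longrightarrow\quad C_Y(f,\cdot)=0 .
\end{equation}

\begin{lemma}\label{sign}
The form $C_Y$ has at most one positive and at most one negative square. In
particular, its rank is at most two.
\end{lemma}

\begin{proof}
For $g$ in the domain of $Y$, write $g=g_1+g_2$, where
$$
 g_1=(Y-i)^{-1}P(Y-i)g,\qquad g_2=(Y-i)^{-1}P^\perp(Y-i)g .
$$
By Lemma \ref{res}, $g_1\in\HH$ for all $g$ in a subspace of codimension at most
one. For such $g$ we also have $Yg_1\in\HH$. Using \eqref{ker} and the equality
$PYg_2=iPg_2$, we get
$$
 C_Y(g,g)=C_Y(g_2,g_2)=2\|Pg_2\|^2\ge0 .
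$$
So there is at most one negative square. The same argument applies to $-Y$.
\end{proof}

Let $r\le4$ be the codimension of $\ker C_X\cap\ker C_D$ in $\Sigma$. Choose a linear
map $\Gamma$ of $\Sigma$ onto $\C^r$ with this kernel. It is continuous, it maps
$\Sch$ onto $\C^r$, and $\Gamma^*:\C^r\to\Sigma'$ is injective. We have
\begin{equation}\label{fact}
 C_X=\Gamma^*A_1\Gamma,\qquad C_D=\Gamma^*A_2\Gamma,
\end{equation}
where $A_1,A_2$ are Hermitian matrices with $\ker A_1\cap\ker A_2=\{0\}$. By
Lemma \ref{sign}, each real linear combination of $A_1$ and $A_2$ has at most one
positive and at most one negative eigenvalue. By \eqref{ker} and Lemma \ref{der},
$\Gamma$ vanishes on $\DD$.

\begin{lemma}\label{ode}
There is a Hermitian matrix $A_0$ such that
\begin{equation}\label{link}
 A_1\Gamma Df-A_2\Gamma Xf=A_0\Gamma f,\qquad f\in\Sch .
\end{equation}
\end{lemma}

\begin{proof}
Since $[X,D]$ is a scalar, the Jacobi identity gives $[D,C_X]=[X,C_D]$ as operators
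from $\Sch$ to $\Sch'$. Put $N=A_1\Gamma D-A_2\Gamma X$. By \eqref{fact}, this
identity reads $N^*\Gamma=\Gamma^*N$. As $\Gamma^*$ is injective, $N$ vanishes on
$\Sch\cap\ker\Gamma$. So $N=A_0\Gamma$ for some matrix $A_0$, and the same identity
shows that $A_0^*=A_0$.
\end{proof}

\begin{lemma}\label{two}
If $\dim\HH\ge2$, then $r\le2$.
\end{lemma}

\begin{proof}
Suppose that $r\ge3$. Since $\ran A_1+\ran A_2=\C^r$, one of the two matrices has
rank two. Then $A_1\cos\theta+A_2\sin\theta$ has rank two for all but finitely many
$\theta\in[0,2\pi)$. After a rotation, we may assume that both $A_1$ and $A_2$ have
rank two. Their ranges meet in a subspace of dimension $4-r\le1$.

Let $v\in\ker A_1$ be a unit vector. The determinant of the form $A_1+tA_2$ on the
three-dimensional space $\ran A_1\oplus\C v$ equals
$$
 t\,\langle A_2v,v\rangle\det(A_1|_{\ran A_1})+O(t^2).
$$
It vanishes for all real $t$, so $\langle A_2v,v\rangle=0$. By polarization,
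$A_2(\ker A_1)\subset\ran A_1$. Similarly, $A_1(\ker A_2)\subset\ran A_2$. Both images
are nonzero, so both coincide with the line $\ran A_1\cap\ran A_2$. Thus there are
vectors $v_1,v_2$ and $u\ne0$ with
$$
 A_1v_1=A_2v_2=0,\qquad A_2v_1=A_1v_2=u .
$$
Put $e=\Gamma^*u\ne0$. We show that $e\perp\HH$ and $e\in\HH$, which is impossible.

The adjoint of \eqref{link} is $D\Gamma^*A_1-X\Gamma^*A_2=\Gamma^*A_0$. Applying it
to $v_1$ and $v_2$, we see that $Xe$ and $De$, like $e$, lie in $\ran\Gamma^*$. In
particular $a^*e\in\Sigma'$, and the expansion in Hermite functions shows that
$e\in L^2$. The range of $\Gamma^*$ annihilates $\DD$. Hence $e$ is orthogonal to
$(a^*-w)\DD=\HH_w$ for every $w$. Since $\dim\HH\ge2$, these hyperplanes are not all
equal. Therefore $e\perp\HH$.

Now choose $f\in\Sch$ with $\Gamma f=v_1+iv_2$. Then $C_Xf=ie$ and $C_Df=e$. It
follows that
$$
 a^*Pf-Pa^*f=0,\qquad aPf-Paf=\sqrt2\,e .
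$$
The first equality shows that $Pf\in\DD$. By Lemma \ref{der}, $aPf\in\HH$. The
second equality then gives $e\in\HH$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf}

By an affine change of variables with determinant one and a multiplication by a
positive number, any convex polynomial of degree at most two can be reduced to
one of
$$
 c,\qquad \xi^2+\eta^2+c,\qquad \eta^2+c,\qquad \eta^2+\xi,\qquad -\eta .
$$
In the third case, a negative $c$ can be made equal to $-1$. The negative spectral
subspaces of the corresponding operators are $\{0\}$, $L^2(\R)$ and the spaces in
the table. This proves (ii)$\Longleftrightarrow$(iii).

The Bargmann transform of $e^{-x^2/2}\PP_n$ is $\PP_n$, which is nearly invariant.
Together with Lemmas \ref{models} and \ref{cov}, this gives
(iii)$\Longrightarrow$(i).

For the remaining implication we need a Hamiltonian that commutes with $P$. We
obtain it as the determinant of the relation \eqref{link}. A similar determinant
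defines the discriminant curve in Liv\v sic's theory of commuting nonselfadjoint
operators \cite{lkmv}. For differential systems attached to the Hermite, sine and
Airy kernels, see \cite{tw}.

\begin{lemma}\label{ham}
Let $r=2$, and put $q(\xi,\eta)=\det(\eta A_1-\xi A_2-A_0)$ and $Q=q(X,D)$. Then
$[Q,P]=0$ as a form on $\Sch$.
\end{lemma}

\begin{proof}
The polynomial $q$ is real and has degree at most two. Put $Q_1=q_\xi(X,D)$ and
$Q_2=q_\eta(X,D)$. Checking on monomials, we find
$$
 i[Q,P]=\tfrac12\big(Q_1C_X+C_XQ_1+Q_2C_D+C_DQ_2\big).
$$
Hence, for $f\in\Sch$,
\begin{equation}\label{qp}
 \langle i[Q,P]f,f\rangle=\Re\langle A_1\Gamma Q_1f+A_2\Gamma Q_2f,\ \Gamma f\rangle .
\end{equation}

For a $2\times2$ matrix $A$, let $\tilde A$ be its adjugate. It depends linearly on
$A$, it is Hermitian when $A$ is, and $A\tilde A=\tilde AA=(\det A)I$. Put
$M=\eta A_1-\xi A_2-A_0$. Differentiating the identity $\tilde MM=qI$, we get
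$$
 q_\xi I=-\tilde A_2M-\tilde MA_2,\qquad q_\eta I=\tilde A_1M+\tilde MA_1 .
$$
Multiply these equalities on the left by $A_1$ and $A_2$, respectively, and add
them. In the term $A_2\tilde MA_1-A_1\tilde MA_2$, the coefficients of $\xi$ and
$\eta$ vanish. We arrive at
$$
 q_\xi A_1+q_\eta A_2=(A_2\tilde A_1-A_1\tilde A_2)M+J,\qquad
 J=A_1\tilde A_0A_2-A_2\tilde A_0A_1 .
$$
Both sides are affine in $(\xi,\eta)$. Apply the coefficients of $1$, $\xi$, $\eta$
to the vectors $\Gamma f$, $\Gamma Xf$, $\Gamma Df$, respectively, and add. By
\eqref{link}, the term containing $M$ contributes nothing, and so
$$
 A_1\Gamma Q_1f+A_2\Gamma Q_2f=J\Gamma f .
$$
Since $J^*=-J$, the right-hand side of \eqref{qp} is zero.
\end{proof}

\begin{proof}[Proof of {\rm(i)$\Longrightarrow$(iii)}]
One-dimensional subspaces were described in Section \ref{dif}. So let
$\dim\HH\ge2$. Then $r\le2$ by Lemma \ref{two}. By Lemma \ref{cov}, we may replace
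$\HH$ by $U\HH$ with $U\in\GG$ at any stage. Note also that if $Q=q(X,D)$ commutes
with $P$ as a form on $\Sch$, then $\langle Pe^{itQ}f,e^{itQ}f\rangle$ has zero
derivative in $t$ for $f\in\Sch$. So $P$ commutes with the group $e^{itQ}$.

\medskip\noindent
{\bf Strips and half-planes.} Suppose that $A_1$ and $A_2$ are linearly dependent
over $\R$, as is always the case for $r\le1$. After a rotation, $C_X=0$. Then $P$
commutes with all the operators $e^{itX}$, so $\HH=L^2(S)$ for a measurable set
$S$. By Lemma \ref{models}(a), $S$ is an interval, and (iii) holds.

\medskip
From now on, $r=2$ and $A_1,A_2$ are linearly independent. Let $q$ and $Q$ be as in
Lemma \ref{ham}. The leading part of $q$ is $q_2(\xi,\eta)=\det(\eta A_1-\xi A_2)$.
By Lemma \ref{sign}, $q_2\le0$. Moreover, $q_2\not\equiv0$. Otherwise $A_1$ would be
a nonzero multiple of ${\rm diag}(1,0)$ in a suitable basis, and the identity
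$q_2\equiv0$ would force $A_2$ to be a multiple of the same matrix. Two cases
remain.

\medskip\noindent
{\bf Ellipses.} Let $q_2$ be negative definite. After applying an element of $\GG$,
we may assume that $P$ commutes with $X^2+D^2$. Then $\HH$ is invariant under the
rotations of $\FF$, and so it is spanned by monomials. By the division property at
the origin, $\HH=\PP_n$ for some $n$, or $\HH=\FF$.

\medskip\noindent
{\bf Parabolas.} Let $q_2$ be degenerate. After a rotation, $A_1$ has rank one.
Then
\begin{equation}\label{one}
 C_X(f,f)=\pm|\varphi(f)|^2
\end{equation}
for a nonzero tempered distribution $\varphi$, and $q_2=-c\xi^2$ with $c>0$. A
translation preserves the form \eqref{one} and removes the term linear in $\xi$. So
we may assume that $P$ commutes with $X^2-\gamma D$ for some real $\gamma$.

Suppose that $\gamma=0$. The equality $[X^2,P]=0$ gives
$\Re\big(\varphi(Xf)\overline{\varphi(f)}\big)=0$ for all $f\in\Sch$. By
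polarization, $\varphi(Xf)=0$ whenever $\varphi(f)=0$. Thus $\varphi$ is annihilated
by $x-x_0$ for some constant $x_0$. It follows that $x_0$ is real and that
$\varphi(f)$ is a nonzero multiple of $f(x_0)$. This contradicts the bound
$|C_X(f,f)|\le2\|f\|\,\|Xf\|$. Hence $\gamma\ne0$.

After a dilation, possibly with a negative factor, we have $\gamma=1$, and $C_X$
still has the form \eqref{one}. Now $\psi^{-1}P\psi$ commutes with $D$. So
$\psi^{-1}P\psi=\chi_S(D)$ for a measurable set $S$. Since $\psi$ commutes with $X$,
passing to Fourier transforms gives
$$
 C_X(\psi h,\psi h)=\int_S\big(|\hat h|^2\big)'\,dt,\qquad h\in\Sch .
$$
By \eqref{one}, this form is nonzero and has a constant sign. Hence the
convolution of $\chi_S$ with any mollifier of the form $|\hat h|^2$ is monotone,
and $S$ is a half-line up to a null set. After a modulation, $\HH$ is either
$\psi H^2$ or its orthogonal complement. Lemma \ref{models}(b) excludes the second
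possibility.
\end{proof}

\section{Proofs of the applications}\label{app}

Theorem \ref{main} and Lemma \ref{models}(c) have the following consequence. If
$\HH$ is nearly invariant and infinite-dimensional, then
\begin{equation}\label{sat}
 F\in\HH,\quad zF\in\FF\quad\Longrightarrow\quad zF\in\HH .
\end{equation}
In other words, $\DD=\HH\cap\Sigma$.

\begin{proof}[Proof of Corollary \ref{cdb}]
The Bargmann transform of $f$ is a constant multiple of $e^{z^2/2}B_1f(\sqrt2z)$,
and $B_1$ multiplies the Fourier transform by $e^{-t^2/2}$. So the spaces
$e^{z^2/2+ibz}PW_a$ are exactly the ranges of the projections $\chi_I(D)$, where $I$
is a bounded interval. This proves the sufficiency.

Conversely, let $\HH=G\HH(E)$ be closed in $\FF$. Then $\HH$ is nearly invariant.
By the closed graph theorem, the norm of $\HH(E)$ is equivalent to the norm
inherited from $\FF$. Since $|x-w|=|x-\bar w|$ on $\R$, we get
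$\|(z-\bar w)F\|\le C\|(z-w)F\|$ for $F\in\DD$. Therefore
\begin{equation}\label{imw}
 |\Im w|\,\|F\|\le C\,\|(z-w)F\|,\qquad F\in\DD,\ w\in\C .
\end{equation}
Suppose that $T_{s\zeta}\HH\subset\HH$ for all $s\ge0$. We have
$\|(z-s\zeta)T_{s\zeta}F\|=\|zF\|$, so \eqref{imw} forces $\zeta$ to be real. The
whole space and the half-plane spaces admit two such vectors $\zeta$ that are
independent over $\R$. So these spaces are excluded.

Thus $\HH=UL^2(I)$ with $I$ bounded, or $\HH=U\psi H^2$. In both cases $\HH$ is
invariant under the operators $Ue^{isX}U^*$, $s\ge0$. Up to scalar factors, these
are Weyl shifts $T_{s\zeta}$, and $\zeta$ must be real. Real Weyl shifts are the
translations of $L^2(\R)$, so $UXU^*$ is a real affine function of $D$. In the
first case, this gives the required form of $\HH$.

In the second case, let $\hat h\in C_c^\infty$. Then $Ue^{isX}\psi h\in\DD$ for large
$s$. Real Weyl shifts preserve the inequality in \eqref{imw}, so it holds for
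$F=U\psi h$ and all $w$. Such functions are dense in $\Sigma$, and so the inequality
holds for every $F\in\Sigma$. This is false for $F=T_w1$ when $|\Im w|$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lagr}]
Put $F_\lambda=F/(z-\lambda)$, and let $\HH$ be the closed span of these functions.
For $\lambda\ne\mu$,
$$
 \frac{F_\lambda(z)F_\mu(w)-F_\mu(z)F_\lambda(w)}{z-w}
 =\frac{F(w)}{(w-\lambda)(w-\mu)}\,\big(F_\mu(z)-F_\lambda(z)\big).
$$
For fixed $w$, the left-hand side is a bounded bilinear map of $\FF\times\FF$ into
$\FF$, evaluated at $(F_\lambda,F_\mu)$. So this map sends $\HH\times\HH$ into $\HH$.
The functions $F_\lambda$ have no common zeros, and it follows that $\HH$ is nearly
invariant. It is infinite-dimensional, and $F\in\HH$ by \eqref{sat}.

Every strip space is contained in a half-plane space. So if $\HH\ne\FF$, then
Theorem \ref{main} places $F$ in some $UH^2$ or $U\Air$. Conversely, if one of
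these proper subspaces contains $F$, then it contains every $F_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lim}]
Let $K_n$ be the kernel of $\HH_n$. By the mean value inequality, the functions
$K_n(z,z)$ are locally uniformly bounded, so the family is normal. Passing to a
subsequence, assume that $K_n\to K$. Let $\HH_*$ be the Hilbert space with the
reproducing kernel $K$, and let $\|\cdot\|_*$ be its norm. We use two standard
facts.
\begin{itemize}
\item If $F_n\in\HH_n$ and $F_n\to F$ pointwise, with $c=\liminf\|F_n\|_{\HH_n}$
finite, then $F\in\HH_*$ and $\|F\|_*\le c$. Indeed, the kernel
$c^2K(z,w)-F(z)\overline{F(w)}$ is a limit of positive semidefinite kernels.
\item Every $F\in\HH_*$ is a locally uniform limit of functions $F_n\in\HH_n$ with
$\|F_n\|_{\HH_n}\to\|F\|_*$. This is clear for finite combinations of kernels, and
it follows in general by a diagonal argument.
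\end{itemize}
By the second fact and Fatou's lemma, $\|F\|\le\|F\|_*$ on $\HH_*$. Put
$$
 \HH=\{F\in\HH_*:\ \|F\|=\|F\|_*\}.
$$
This is the null space of the nonnegative form $\|\cdot\|_*^2-\|\cdot\|^2$. Hence
it is a closed subspace of both $\HH_*$ and $\FF$, and the two inner products agree
whenever one of the factors is in $\HH$.

We claim that
\begin{equation}\label{gain}
 F\in\HH_*,\quad F(w)=0\quad\Longrightarrow\quad H=\frac{F}{z-w}\in\HH .
\end{equation}
Let $F\ne0$, and take $F_n\to F$ with bounded norms. By Hurwitz's theorem, $F_n$ has
a zero $w_n$ with $w_n\to w$. The functions $H_n=F_n/(z-w_n)$ belong to $\HH_n$ and
converge to $H$ locally uniformly. For large $R$ we have
$\int_{|z|>R}|H_nW_n|^2dm\le CR^{-2}$, uniformly in $n$. Hence
$\|H_n\|_{\HH_n}\to\|H\|$, and the first fact gives \eqref{gain}.

In particular, $\HH$ is nearly invariant. If $\HH=\{0\}$, then the nonzero functions
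in $\HH_*$ have no zeros. So $\HH_*=\{0\}$, or $\HH_*$ is spanned by a Gaussian and
$K$ has the form (b) with $k=0$.

Let $\HH\ne\{0\}$, and choose $F_0\in\HH$ with $F_0(0)=1$. Applying \eqref{gain} to
$F-F(0)F_0$, we see that $\HH_*\subset(\HH+z\HH)\cap\FF$. If $\HH$ is
infinite-dimensional, then \eqref{sat} gives $\HH_*=\HH$, and (a) holds. Otherwise
$\HH=G\PP_k$ and $\HH_*\subset G\PP_{k+1}$. Then either $\HH_*=\HH$, or
$\HH_*=\HH\oplus\C e$, where $e$ is orthogonal to $\HH$ in both inner products. In
the latter case (b) holds with $t=\|e\|^2/\|e\|_*^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rnm}]
By Taylor's formula, there are polynomials $h_n$ of degree at most two such that
$$
 nV(z_n+r_nz)=|z|^2+2\Re h_n(z)+o(1)
$$
uniformly on compact sets. Put
$$
 W_n(z)^2=\pi^{-1}\exp\big(2\Re h_n(z)-nV(z_n+r_nz)\big),\qquad
 \HH_n=e^{-h_n}\PP_n .
$$
The rescaled eigenvalues form a determinantal process with the kernel
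$K_n(z,w)W_n(z)W_n(w)$, where $K_n$ is the reproducing kernel of $\HH_n$ (see, e.g.,
\cite{akm}). It remains to apply Theorem \ref{lim}.
\end{proof}

\subsection{Final remarks}
Case (b) cannot be omitted from Theorem \ref{lim}. Take $\HH_n=\PP_{k+1}$, and add
to $\pi^{-1}e^{-|z|^2}$ a radial density of total mass $cn^{-2k}$ supported on
$\{n\le|z|\le n+1\}$. In the limit, the norm of $z^k$ increases, while the norms
of the lower monomials stay the same.

The Gaussian weight enters our proof through Lemma \ref{der} and through the
action of $\GG$. Other Fock-type spaces have no comparable group of symmetries,
and we have no classification for them.

\medskip\noindent
{\bf Problem.} Describe the nearly invariant subspaces of $\FF_W$ for
$W(z)=e^{-|z|^\alpha}$, where $\alpha\ge1$ and $\alpha\ne2$. Do they still fall into
countably many families, each depending on finitely many parameters?

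\end{document}
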